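# Desingularizing Clifford tori without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapouleas and Wiygul desingularized two families of unions of Clifford tori in $\mathbb S^3$, imposing a symmetry group whose order grows with the genus. We desingularize the same configurations with no symmetry, prescribing the number of handles on each intersection circle independently. It follows that every large genus $g$ is realized by an embedded minimal surface in $\mathbb S^3$ with trivial symmetry group, and that the number of such surfaces grows faster than any power of $g$.

## 1. Introduction

In $\mathbb S^3\subset\mathbb C^2$ let, for $k\ge2$,
$$W_k=\{\operatorname{Im}((\bar z_1z_2)^k)=0\},\qquad W_k'=W_k\cup\{|z_1|=|z_2|\}.$$
The $k$ Clifford tori of $W_k$ meet along $C_1=\{z_2=0\}$ and $C_2=\{z_1=0\}$. In $W_k'$ there are $2k$ further intersection circles $C'_1,\dots,C'_{2k}$, numbered consecutively. Let $W$ be either configuration. We denote its intersection circles by $C_v$, $v\in V$, and the number of tori through $C_v$ by $k_v\in\{2,k\}$.

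### Previous results

The main theorem of Kapouleas–Wiygul [KW, Theorem 7.1] desingularizes $W$ by placing $N_v$ periods of a Karcher–Scherk tower along $C_v$. It requires $N_v=kmn_v$ for $W_k$ and $N_v=2kmn_v$ for $W_k'$, with the $n_v$ fixed and $m$ large. For $W'_k$ only three of the $n_v$ are independent. The surfaces have at least $m$ symmetries.

Highly symmetric desingularizations, also of low genus, were obtained from the Plateau problem in [CS] and [KW2]. Two extensions are announced in [KW, §8]. One still has a large group. The other, for $k=2$, allows all large $N_v$ compatible with a group of order four, and rests on an announced general theorem.

Ketover [Ke] showed that the number of embedded minimal surfaces of genus $g$ in $\mathbb S^3$ tends to infinity. The best lower bound I know is linear: $\lfloor (g-1)/4\rfloor+1$, due to Karpukhin–Kusner–McGrath–Stern [KKMS]. Platt–Schulz–Wood [PSW] recently gave a computer-assisted construction of a free boundary minimal surface in the ball with trivial symmetry group. I know of no earlier closed embedded example in $\mathbb S^3$.

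### New results

For $k\geq 3$ we define two constants $\xi_k\in(0,1)$ and $\eta_k\in\mathbb R$ in §§2–3. Call an integer $N$ *$\delta$-nonresonant* if $\operatorname{dist}(N\xi_k\pm\eta_k,\mathbb Z)\ge\delta$ for both signs. For small $\delta$, at least one of any three consecutive integers is $\delta$-nonresonant (§6).

**Theorem A.** *Given $k\ge2$ and $\delta>0$ there is $p$ with the following property. Let $W=W_k$ or $W'_k$, and let $(N_v)_{v\in V}$ be integers with*
$$N_{\min}\ge p,\qquad N_{\max}\le \exp(N_{\min}/p).\tag{1}$$
*Assume one of the following:*

* *(a) $k=2$;*
* *(b) $k\ge3$, and the numbers attached to $C_1$ and $C_2$ are $\delta$-nonresonant;*
* *(c) $k$ divides every $N_v$, and the number attached to $C_j'$ depends only on the parity of $j$.*

*Then there is a closed connected embedded minimal surface of genus $1+\sum_v(k_v-1)N_v$ that desingularizes $W$ with exactly $N_v$ periods along $C_v$. More precisely, it is a normal graph of $C^2$ norm at most $e^{-cN_{\min}}$ over one of the surfaces $\Sigma_\varphi$ of §4. These surfaces converge to $W$ as varifolds when $N_{\min}\to\infty$.*

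Cases (a) and (b) use no symmetry and no divisibility. Case (c) contains all the families of [KW, Theorem 7.1] for large $m$, and needs neither a large common divisor nor bounded ratios. I do not treat resonant numbers outside case (c), or numbers violating (1).

**Theorem B.** *For each $k\ge2$ there is $c_k>0$ such that, for every sufficiently large $g$, the sphere $\mathbb S^3$ contains at least $c_kg^{2k}$ pairwise noncongruent closed embedded minimal surfaces of genus $g$ whose symmetry group in $O(4)$ is trivial. Their areas are $2\pi^2(k+1)+o(1)$. In particular, the number of congruence classes of genus $g$ grows faster than any power of $g$.*

### Method

Each tower is first corrected to an exact minimal surface in the spherical metric, using its own symmetries. The gluing error is then exponentially small, so a linear estimate with polynomial loss suffices. We prove this estimate by decomposing under the symmetries of each tower separately. The remaining obstructions come from sliding the towers along their circles, and are removed variationally.

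The Dirichlet-to-Neumann reduction in §2 follows Wiygul [W], who treated double periods for all $k$ and found a single resonance for $k=3$. Proposition 2 shows that there is at most one for every $k$. We also use standard Fredholm theory on cylindrical ends [LM], finite-dimensional extensions of weighted spaces as in [KMP], and variational Lyapunov–Schmidt reduction.

Constants $c,C>0$ depend only on $k$ and $\delta$. Functions are complex valued in the linear analysis.

## 2. Jacobi fields on the Euclidean tower

Put $\theta_j=j\pi/k$. We use the following properties of the Karcher–Scherk tower $S\subset\mathbb C\times\mathbb R\ni(x,z)$ of order $k$; see [Ka] and [KW, §2].

**(T1)** $S$ is invariant under
$$\gamma(x,z)=(e^{i\pi/k}x,z+\pi),\quad \rho(x,z)=(e^{2\pi i/k}x,z),\quad \iota(x,z)=(\bar x,-z),\quad \mathsf m(x,z)=(x,\pi-z).$$
Its primitive translation is $\tau=\gamma^2\rho^{-1}$, of length $2\pi$. It meets the axis orthogonally, exactly at $z\in\pi\mathbb Z$.

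**(T2)** Outside a cylinder, $S$ consists of $2k$ wings. In the coordinates $x=e^{i\theta_j}(s+it)$, wing $j$ is a graph $t=O(e^{-s})$ over $\{s\ge R\}$, with the same decay for all derivatives. On it the unit normal is $\nu=(-1)^j\partial_t+O(e^{-s})$. The maps $\gamma,\iota$ reverse $\nu$, and $\rho,\mathsf m$ preserve it.

**(T3)** $\Omega=S\cap\{|z|\le\pi/2\}$ is conformally the closed unit disc $\{w=re^{i\vartheta}\}$ minus the points $e^{i\theta_j}$. The boundary arcs lie alternately in $z=\pm\pi/2$. The symmetry $\mathsf m\gamma$ acts by $\vartheta\mapsto\vartheta+\pi/k$. The Gauss map is $w^{k-1}$, up to an isometry preserving the vertical axis. On wing $0$ we have $s=-\log|1-w|+\text{const}+o(1)$.

Let $L=\Delta+|A|^2$. On the disc, the regular separated solutions of $Lu=0$ are $u_m(r)e^{im\vartheta}$, where (cf. [KW, §6])
$$u_m=\Big(|m|+(k-1)\frac{1-r^{2k-2}}{1+r^{2k-2}}\Big)r^{|m|},\qquad u_m(1)=|m|,\qquad u_m'(1)=m^2-(k-1)^2.\tag{2}$$
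Since $u_0>0$ inside the disc, the first Dirichlet eigenvalue is $0$, with eigenfunction $u_0$.

For $\xi\in\mathbb R$ and $l\in\mathbb Z/2k$, a function lies in the **sector** $(\xi,l)$ if
$$u\circ\gamma=-e^{i\pi(\xi+l/k)}u,\qquad u\circ\rho=e^{2\pi il/k}u.$$
Then $u\circ\tau=e^{2\pi i\xi}u$, and norms are taken over one period. The sectors $(\xi,l)$ and $(\xi+1,l+k)$ coincide. Multiplication by $e^{i\xi z}$ maps $(0,l)$ to $(\xi,l)$. On the wings, a normal field $F(s)e^{i\xi z}e^{il\theta_j}\partial_t$ corresponds to a function in the sector $(\xi,l)$.

The Jacobi fields $J=\nu_3$ and $\Theta=\langle ix,\nu\rangle$ lie in $(0,0)$, and $T=\nu_1+i\nu_2$ lies in $(0,1)$. On wing $0$ they are asymptotic to $0$, $s$ and $i$ respectively.

**Lemma 1.**

*(a) The bounded $\tau$-periodic Jacobi fields are spanned by $J,T,\bar T$.*

*(b) For $l\ne0,\pm1$, the sector $(0,l)$ contains a Jacobi field equal to $s+\alpha_l+o(1)$ on wing $0$, with $\alpha_l<0$.*

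*(c) Let $\Gamma$ be one of the $k$ curves of $S\cap\{z=-\pi/2\}$, parametrized by arclength, and let $\Gamma_{R'}$ be its truncation at $s=R'$. Then $x''=(\partial_zJ)T$ along $\Gamma$, and*
$$d:=\int_\Gamma x\,\overline{x''}=\lim_{R'\to\infty}\big(2R'-|\Gamma_{R'}|\big)>0 .$$

*Proof.* (a) This is due to Montiel–Ros [MR]. A bounded field extends smoothly over the punctures of $S/\tau$. Its even and odd parts under $\mathsf m$ solve the Neumann and Dirichlet problems on the disc, so (2) gives the claim.

(b) By conjugation we may take $2\le l\le k$. For these $l$, and for $l=0$, put
$$U_l=\sum_{m\equiv k+l\ (2k)}\frac{u_m(r)}{u_m'(1)}e^{im\vartheta}.$$
Its Neumann data are a sum of Dirac masses at the punctures. So $U_l$ extends by even reflection to a Jacobi field in the sector $(0,l)$.

Since $u_m(r)/u_m'(1)=r^{|m|}(|m|^{-1}+O(m^{-2}))$, the function $kU_l+\log|1-w|$ is continuous at $w=1$. Hence $kU_l=s+\alpha_l+o(1)$. By (a), $kU_0-\Theta$ is a multiple of $J$, so $\alpha_0=0$.

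Let $\lambda(m)=m/(m^2-(k-1)^2)$. Let $w\to1$ along the real axis in $U_l-U_0$, grouping the terms as below. The groups are $O(j^{-2})$ uniformly in $r$, so
$$\frac{\alpha_l}k=\lambda(k-l)+\sum_{j=1,3,5,\dots}\Big[\lambda(jk+l)+\lambda(jk+2k-l)-2\lambda(jk)\Big].$$
Here $\lambda(k-l)\le0$, and $\lambda$ is strictly decreasing on $[k,\infty)$. Thus $\alpha_l<0$.

(c) Along $\Gamma$ the vertical direction is principal, with $d\nu(\partial_z)=(\partial_zJ)\partial_z$. Minimality gives the formula for $x''$, and integration by parts gives the second expression for $d$.

Let $e_1,e_2$ be the unit directions of the two asymptotes of $\Gamma$. By (T3), $x'$ turns monotonically from $-e_1$ to $e_2$ through the angle $\pi-\pi/k$. So $x'=-ae_1+be_2$ with $a,b>0$ and $a+b>1$. Since $\int_{\Gamma_{R'}}(a+b)=2R'+o(1)$, we get $d=\int_\Gamma(a+b-1)>0$. ∎

**Proposition 2.** *Let $\xi\notin\mathbb Z$. If $k=2$, no sector $(\xi,l)$ contains a nonzero $L^2$ Jacobi field. If $k\geq3$, there is $\xi_k\in(0,1)$ such that only the four sectors $(\pm\xi_k,\pm1)$ can contain one. If they do, then $0$ is a simple eigenvalue of $L$ in each of them, and this eigenvalue has nonzero derivative in $\xi$.*

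*Proof.* For $\xi\notin\mathbb Z$ there is no zero frequency on the wings. So $L:H^2\to L^2$ is self-adjoint and Fredholm in each sector. Let $I(u)=\int_\Omega|\nabla u|^2-|A|^2|u|^2$, which is conformally invariant. Let $f=\sum f_me^{im\vartheta}$ be the trace of $u$ on the unit circle. Only $m\equiv l \pmod k$ occur.

Suppose first that $k\mid l$ and that $u$ is an $L^2$ Jacobi field. Then $f_0=0$ by (2), and
$$0=I(u)=2\pi\sum_{|m|\ge k}\big(|m|-(k-1)^2/|m|\big)|f_m|^2 .$$
So $f=0$, and $u$ is a multiple of $J$ on $\Omega$, hence everywhere. As $\xi\notin\mathbb Z$, we get $u=0$.

We may now assume $1\le l\le k-1$. Let $\psi(y)$, $0<y<\pi$, be the restriction of $f$ to one bottom arc, with $y=k\vartheta+\text{const}$. As $u$ ranges over the $H^1$ functions of the sector, $\psi$ ranges over the trace space $\mathcal H$ of $H^1(\Omega)$ on this arc. This space is independent of $\xi$.

On the bottom arcs we have $f(\vartheta+\pi/k)=-e^{i\pi(\xi+l/k)}f(\vartheta)$. Therefore, with $\hat\psi(\mu)=\int_0^\pi\psi e^{-i\mu y}dy$,
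$$2\pi|f_m|=|\hat\psi(m/k)|\,\big|1-e^{i\pi(\xi+(l-m)/k)}\big| .$$
The mode $m=0$ is absent, so for given $\psi$ the Jacobi extension uniquely minimizes $I$. It lies in $H^1(\Omega)$ by the Poincaré inequality on the strip-like ends. By (2), its energy is a positive constant times
$$Q^\xi(\psi)=\cos^2\tfrac{\pi\xi}2\;q_{l/k-1}(\psi)+\sin^2\tfrac{\pi\xi}2\;q_{l/k}(\psi),$$
where
$$q_a(\psi)=\sum_{\mu\in a+2\mathbb Z}\Lambda(\mu)|\hat\psi(\mu)|^2,\qquad \Lambda(\mu)=|\mu|-\frac{(1-1/k)^2}{|\mu|}.$$
Nonzero $L^2$ Jacobi fields give nonzero elements of the kernel of $Q^\xi$. Note that $q_{-a}(\psi)=q_a(\bar\psi)$.

*Step 1: if $a\notin\mathbb Z$, then $q_a$ is positive definite on $\{\int\psi=0\}$.* Take $0<a<1$, and let $\sum'$ run over $\mu\in a+2\mathbb Z$ with $\mu\ne a$. We have
$$\frac1{a(1-a^2)}-\frac1{(2-a)((2-a)^2-1)}=\frac6{a(1+a)(2-a)(3-a)}\ge\frac32>\sum_{n\ge2}\frac1{n(n^2-1)} .$$
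Hence $\sum'\frac1{|\mu|(\mu^2-1)}<\frac1{a(1-a^2)}$. By Parseval's identity, the constraint reads $\hat\psi(a)/a=-\sum'\hat\psi(\mu)/\mu$. For $\psi\neq0$, Cauchy–Schwarz now gives
$$(a^{-1}-a)|\hat\psi(a)|^2<{\sum}'(|\mu|-|\mu|^{-1})|\hat\psi(\mu)|^2 .$$
This proves the claim, because $\Lambda(\mu)\ge|\mu|-|\mu|^{-1}$.

Consequently $Q^\xi$ is not nonpositive on any two-dimensional space. Its kernel has dimension at most one, and is trivial if $Q^\xi$ takes a negative value.

*Step 2: if $2\le l\le k-2$, then $Q^\xi$ takes a negative value.* After conjugating if necessary, the two forms are $q_{1-a}$ and $q_{-a}$ with $2/k\le a\le1/2$. We find one $\psi$ making both negative. We may increase $\Lambda$ by replacing $1-1/k$ with $1-a/2$. Then
$$\Lambda(1-a)=-a-\frac{a^2}{4(1-a)},\quad \Lambda(1+a)=\frac{3a+\frac34a^2}{1+a},\quad \Lambda(a)=1+\frac{3a}4-\frac1a,\quad \Lambda(2-a)=\frac34(2-a).$$
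Take $\psi=e^{i\kappa y}\sin^\sigma y$ with $\sigma>0$. It decays exponentially in $s$, so it lies in $\mathcal H$. We have $|\hat\psi(\kappa+t)|=|c(t)|$, where $c(t)=\int_{-\pi/2}^{\pi/2}\cos^\sigma y\,\cos ty\,dy$. Integration by parts gives $(\sigma+t+2)c(t+2)=(\sigma-t)c(t)$. Telescoping $(\sigma+t)^2c(t)^2$ then gives
$$\sum_{t=t_0,t_0+2,\dots}t\,c(t)^2=\frac{(\sigma+t_0)^2}{4\sigma}c(t_0)^2 .$$

If $a\le3/8$, choose $\kappa=1-a$ and $\sigma=2a$. Use $\Lambda(\mu)\le|\mu|$ for all terms with $|t|\ge2$. This yields
$$q_{1-a}\le c(0)^2\big(\Lambda(1-a)+a\big)<0,\qquad q_{-a}\le c(1)^2\Big(\frac{(1+2a)^2}{4a}-\frac{2-a}{2a}\Big)=c(1)^2\,\frac{4a^2+6a-3}{4a}<0 .$$

If $3/8\le a\le1/2$, choose $\kappa=\frac12-a\in[0,\frac18]$ and $\sigma=1$. Now $t$ runs over $\pm\frac12+2\mathbb Z$, and $c(t)^2=2/(t^2-1)^2$. In either $q/2$, the terms with $|t|\ge5/2$ contribute at most
$$\frac{21}{20}\sum_{t=5/2,7/2,\dots}\frac t{(t^2-1)^2}=\frac{21}{20}\Big(\frac19+\frac1{25}\Big)<0.16 .$$
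The remaining two terms contribute, respectively,
$$\tfrac{16}9\Lambda(1-a)+\tfrac{16}{25}\Lambda(1+a)\le\big(-\tfrac{16}9\cdot\tfrac{23}{20}+\tfrac{16}{25}\cdot\tfrac{12}5\big)a<-0.18,$$
$$\tfrac{16}9\Lambda(a)+\tfrac{16}{25}\Lambda(2-a)\le-\tfrac{10}9+\tfrac{39}{50}<-0.3 .$$
So both forms are negative.

*Step 3: $l=1$.* The case $l=k-1$ follows by conjugation. All weights in $q_{1/k-1}$ are positive, except one which vanishes. The corresponding exponential is not in $\mathcal H$, because the arc has infinite length in $S$. Thus $q_{1/k-1}$ is positive definite. For $k=2$ the same holds for $q_{1/k}$, and we are done.

For $k\ge3$ and $0<|\xi|<1$, the form $Q^\xi$ is a positive multiple of $q_{1/k}+\cot^2\frac{\pi\xi}2\,q_{1/k-1}$, which strictly decreases in $|\xi|$. By Step 1, it has a kernel for at most one value $|\xi|=\xi_k$. If there is none, put $\xi_k=1/2$.

Otherwise the kernel is spanned by one function $\psi$, and $Q^{\xi_k}\ge0$. So $0$ is the lowest eigenvalue of $-L$, and it is simple. For nearby $\xi$, the lowest eigenvalue is at most the Rayleigh quotient of the Jacobi extension of $\psi$, with equality at $\xi_k$. Both are smooth in $\xi$, so their derivatives at $\xi_k$ agree. This derivative is a positive multiple of $q_{1/k}(\psi)-q_{1/k-1}(\psi)<0$. ∎

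## 3. Exact towers in the sphere

Fix a large $R$ and a cutoff function $\chi(s)$ equal to $0$ for $s\le R$ and to $1$ for $s\ge R+1$. Let $\mathcal U\subset\mathbb C$ be the union of the disc $\{|x|<R-2\}$ and the half-strips $\{e^{i\theta_j}(s+it):s>0,\ |t|<1\}$. Let $\chi_j$ equal $\chi(s+1)$ on the $j$th half-strip and $0$ elsewhere. Put
$$F(s,t)=\cos t\,(\cos s,\sin s)+i\sin t\,(-\sin s,\cos s),$$
$$\zeta_\varepsilon(x)=\Big(1-\sum\chi_j\Big)(1,\varepsilon x)+\sum\chi_j\operatorname{diag}(1,e^{i\theta_j})F(\varepsilon s,\varepsilon t),\qquad \Phi_\varepsilon(x,z)=e^{i\varepsilon z}\frac{\zeta_\varepsilon(x)}{|\zeta_\varepsilon(x)|}.$$
The metrics $g_\varepsilon=\varepsilon^{-2}\Phi_\varepsilon^*g_{\mathbb S^3}$ on $\mathcal U\times\mathbb R$ extend smoothly through $\varepsilon=0$, and $g_0$ is Euclidean. They are invariant under $\gamma,\rho,\iota$, and $\mathsf m^*g_\varepsilon=g_{-\varepsilon}$. For $s\ge R$, the map $\Phi_\varepsilon$ gives rescaled Fermi coordinates along a torus of $W_k$:
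$$g_\varepsilon=ds^2+dt^2+dz^2-2\sin(2\varepsilon t)\,ds\,dz .$$
In particular, the coefficients do not depend on $s$, and $\{t=0\}$ is minimal.

**Lemma 3.** *For small $|\varepsilon|$ there is a $g_\varepsilon$-minimal graph $S_\varepsilon$ over $S$, invariant under $\gamma,\rho,\iota$. It depends smoothly on $\varepsilon$ in $e^{-s/2}C^{10,\alpha}$, with $S_0=S$ and $S_{-\varepsilon}=\mathsf mS_\varepsilon$.*

*Proof.* Take graphs along an equivariant transverse field equal to $(-1)^j\partial_t$ on wing $j$. The mean curvature is a smooth map of $\varepsilon$ and of the invariant graph function in $e^{-s/2}C^{10,\alpha}$, with values in $e^{-s/2}C^{8,\alpha}$.

Invariant graph functions are odd in $z$ on wing $0$. So $L$ has no indicial root in $(-1,1)$ on these spaces, and is Fredholm of index zero. By Lemma 1(a), its kernel lies in the span of $J$. But the normal field $J\nu$ is not $\iota$-invariant. The implicit function theorem applies, and its uniqueness statement gives the last assertion. ∎

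We identify $S_\varepsilon$ with $S$. On the wings its Jacobi operator is
$$L_\varepsilon=\partial_s^2+\partial_z^2+4\varepsilon^2+O(e^{-s/2}),\tag{3}$$
where the error is a second-order operator depending smoothly on $\varepsilon$.

Consider the annuli $e^{iz}(\cos r,e^{i\theta_j}\sin r)$ of $W_k$, with normals $\partial_t=ie^{iz}(-\sin r,e^{i\theta_j}\cos r)$. The Hopf field $(iz_1,iz_2)$ is tangent to them. The other Killing fields are spanned by $(0,iz_2)$, $(-\bar cz_2,cz_1)$ and $c(-\bar z_2,\bar z_1)$, with $c\in\mathbb C$. By direct computation, the complex span of their normal components has the basis
$$\tfrac12\sin 2r,\qquad e^{\pm i\theta_j}\cos2r,\qquad e^{\pm i(2z+\theta_j)}.\tag{4}$$
The Killing fields induce exact Jacobi fields on $S_\varepsilon$. After rescaling, these agree with (4) up to $O(e^{-s/2})$, and lie in the sectors $(0,0)$, $(0,\pm1)$ and $\pm(2\varepsilon,1)$. The Hopf field $\partial_z$ induces a Jacobi field $J_\varepsilon=O(e^{-s/2})$ in the sector $(0,0)$, with $J_0=J$.

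### Small frequencies

Let $\mathsf c(s),\mathsf s(s)$ solve $y''+(4\varepsilon^2-\xi^2)y=0$ with Cauchy data $(1,0)$ and $(0,1)$ at $s=0$. Let $X_l$ consist of the functions in the sector $(0,l)$ of the form
$$f=w+\chi\,(a\,\mathsf c+b\,\mathsf s),\qquad w\in e^{-s/4}H^2,\quad a,b\in\mathbb C,$$
where the second term is written on wing $0$ and extended by symmetry. We regard $X_l$ as the fixed Hilbert space of triples $(w,a,b)$. By (3), the operator
$$P_{\varepsilon,\xi}f=e^{-i\xi z}L_\varepsilon(e^{i\xi z}f),\qquad P_{\varepsilon,\xi}:X_l\to e^{-s/4}L^2,$$
is bounded and depends smoothly on $(\varepsilon,\xi)$ near $(0,0)$.

**Proposition 4.** *There is $\xi_0\in(0,\frac12)$ such that the following holds for $|\varepsilon|,|\xi|\le\xi_0$, $f\in X_l$ and $E=\|P_{\varepsilon,\xi}f\|$.*

*(i) If $l\neq\pm1$, then $|a|\le C(|b|+E)$. If moreover $\xi=0$, then $a=\alpha_l(\varepsilon)b+O(E)$. Here $\alpha_0(\varepsilon)=0$, while for $l\ne0$ we have $\alpha_l(\varepsilon)\to\alpha_l<0$ as $\varepsilon\to0$.*

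*(ii) If $l=\pm1$, then $b=\xi(\xi-2l\varepsilon)\,h_l(\varepsilon,\xi)\,a+O(E)$, where $h_l$ is smooth and $h_l(0,0)=-d<0$.*

*(iii) If $\xi\neq0$, then $\|f\|\le C(|a|+|b|+\xi^{-2}E)$. If $\xi=0$, then $\|f-cJ_\varepsilon\|\le C(|a|+|b|+E)$ for some $c$, which is zero unless $l=0$.*

*Proof.* In a sector $(0,l)$, the only indicial root of $L$ in $(-1,1)$ is the double root $0$. By self-adjointness and the relative index formula, $L$ has index $-1$ on $e^{-s/4}H^2$. So $P=P_{0,0}$ has index $1$.

Put $c(f)=\int fJ/\int J^2$, and consider the maps
$$f\mapsto(Pf,b)\quad(l\ne0,\pm1),\qquad f\mapsto(Pf,a)\quad(l=\pm1),\qquad (f,\lambda)\mapsto(Pf-\lambda J,b,c)\quad(l=0).$$
They have index zero. On the kernel of the second map, Green's identity with $T$ or $\bar T$ forces $b=0$. On the kernel of the third, Green's identity with $J$ forces $\lambda=0$. So all three are injective by Lemma 1(a). They are therefore isomorphisms, and remain so for small $(\varepsilon,\xi)$, with smoothly varying inverses. With Lemma 1(b), this proves (i) and (iii) for $l\ne0$.

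Below we use the flux
$$\mathcal F(u,u')=\int_{S\cap\{z=-\pi/2,\ s\le R'\}}\big(\overline{u'}\,\partial_zu-u\,\partial_z\overline{u'}\big).$$

*The case $l=1$.* The case $l=-1$ is conjugate. We have $b=\beta(\varepsilon,\xi)a+O(E)$ with $\beta$ smooth. By (4), $\beta$ vanishes on the lines $\xi=0$ and $\xi=2\varepsilon$. So it factors as claimed.

To compute $h=h_1(0,0)$, set $\varepsilon=0$ and take the kernel element $f$ with $a=i$. Expand
$$e^{i\xi z}f=T+\xi u^{(1)}+\xi^2u^{(2)}+O(\xi^3).$$
All coefficients are Jacobi fields. The function $Y=zT-xJ$ is a Jacobi field coming from rotations, and $xJ$ decays. Uniqueness for the differentiated equation therefore gives $u^{(1)}=iY$. Quasiperiodicity then gives
$$u^{(2)}\circ\tau-u^{(2)}=-2\pi Y-2\pi^2T .$$
On wing $0$, $u^{(2)}=i(\frac12s^2-\frac12z^2+hs)$ up to exponentially decaying terms. Apply Green's identity to $u^{(2)}$ and $T$ on one period, truncated at $s=R'$. On $\Gamma$ we have $\partial_zT=J=0$ and $|T|=1$. By Lemma 1(c), up to $o(1)$,
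$$4\pi k(R'+h)=2\pi\mathcal F(Y,T)=2\pi k\int_{\Gamma_{R'}}(1-x\overline{x''})=2\pi k(2R'-2d).$$
Hence $h=-d$.

*The case $l=0$.* Inverting the third map, and using $\lambda=0$, gives
$$a=A_1b+A_2c+O(E),\qquad 0=B_1b+B_2c+O(E),\qquad \|f\|\le C(|b|+|c|+E),\tag{5}$$
with $A_i,B_i$ smooth in $(\varepsilon,\xi)$. At $\xi=0$, the field $J_\varepsilon$ and the first field in (4) are independent exact solutions with $a=0$. So all $A_i,B_i$ vanish at $\xi=0$. Composition with $\iota$ preserves $a,b,c,J$ and replaces $\xi$ by $-\xi$. Thus the $A_i,B_i$ are even in $\xi$, and each is $\xi^2$ times a smooth function.

Let $B$ be the value of $B_2/\xi^2$ at $(0,0)$. For $\varepsilon=0$, take the solution of $P_{0,\xi}f=B_2J$ with $b=0$ and $c=1$. Expand $e^{i\xi z}f=J+\xi u^{(1)}+\xi^2u^{(2)}+\cdots$.

The dilation field $D=zJ+\langle x,\nu\rangle$ is a Jacobi field. The function $\langle x,\nu\rangle$ decays, and is orthogonal to $J$ by parity under $\mathsf m$. So $u^{(1)}=iD$, and
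$$Lu^{(2)}=BJ,\qquad u^{(2)}\circ\tau-u^{(2)}=-2\pi D-2\pi^2J.$$
Green's identity with $R'\to\infty$ gives
$$B\int J^2=-2\pi\mathcal F(D,J)=2\pi k\int_\Gamma\langle x,x''\rangle=2\pi kd\neq0 .$$
For $\xi\ne0$, (5) now yields $|c|\le C(|b|+\xi^{-2}E)$, and then $|a|\le C(|b|+E)$. For $\xi=0$ it yields $a=O(E)$, and we make $c$ vanish by subtracting a multiple of $J_\varepsilon$. This proves (i) and (iii). ∎

### The other frequencies

**Proposition 5.** *For $k\geq3$ there is $\eta_k\in\mathbb R$ for which the following holds. Fix $\xi_0,\delta>0$, let $N$ be large, and let $\xi\in\frac1N\mathbb Z$ satisfy $\operatorname{dist}(\xi,\mathbb Z)\ge\xi_0$. If $k=2$, or $k\mid l$, or $N$ is $\delta$-nonresonant, then*
$$\|u\|_{H^2}\le CN\|L_{1/N}u\|_{L^2}$$
*for all $u\in H^2$ in the sector $(\xi,l)$.*

*Proof.* By Proposition 2 and compactness, the inverse is uniformly bounded outside small neighborhoods of the four exceptional sectors. If these contain no Jacobi field, put $\eta_k=0$.

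Otherwise, near $(\xi_k,1)$ there is one small eigenvalue. It is smooth in $(\varepsilon,\xi)$ and vanishes transversally along a curve $\xi=\xi_k+\eta_k\varepsilon+O(\varepsilon^2)$. This defines $\eta_k$.

The reflection $\mathsf m$ sends $(\varepsilon,\xi,l)$ to $(-\varepsilon,-\xi,l)$, and conjugation sends it to $(\varepsilon,-\xi,-l)$. So the four zero curves are $\xi=\pm\xi_k\pm\eta_k\varepsilon+O(\varepsilon^2)$. If $N$ is $\delta$-nonresonant and $\varepsilon=1/N$, then $\xi$ is at distance at least $\delta/(2N)$ from them. The small eigenvalue then has modulus at least $c/N$. ∎

## 4. The linear estimate

The configuration $W$ is the preimage, under the Hopf map, of a connected geodesic graph in $\mathbb S^2$ with vertex set $V$. Over each edge lies a flat annulus $[0,\ell]\times\mathbb R/2\pi\mathbb Z$, with coordinates $(r,z)$ and Jacobi operator $\partial_r^2+\partial_z^2+4$. Here $\ell$ is $\pi/2$, $\pi/4$ or $\pi/(2k)$. Near $C_v$ we measure $r$ from $C_v$ and put $s=N_vr$. Let $r_0=\pi/(100k)$, and write $N=N_{\max}$ from now on.

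For each $v$ choose $\mathsf U_v\in U(2)$ taking the germ of $W_{k_v}$ along $C_1$ to the germ of $W$ along $C_v$. Given $\varphi\in(\mathbb R/2\pi\mathbb Z)^V$, replace $W$ near $C_v$ by
$$e^{i\varphi_v}\,\mathsf U_v\,\Phi_{1/N_v}(S_{1/N_v}),$$
using the tower of order $k_v$. Cut off the graph functions of its wings between $r=r_0$ and $r=2r_0$, and call the result $\Sigma_\varphi$.

For large $N_{\min}$, this is a closed connected embedded surface with normal injectivity radius at least $c/N$. Each period contributes $2-2k_v$ to the Euler characteristic, so the genus is $1+\sum(k_v-1)N_v$. The mean curvature is $O(e^{-cN_{\min}})$ in $C^5$. The surface coincides with $W$ on the *flat parts* $2r_0\le r\le\ell-2r_0$.

Let $J_v$ be the normal component of the Hopf field near $C_v$, extended by zero across the flat parts. It is the normal velocity produced by varying $\varphi_v$. Let $\mathfrak k$ be the orthogonal complement of the Hopf field in $\mathfrak{so}(4)$, and put
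$$K=\Big\{\langle\kappa,\nu\rangle+\sum c_vJ_v:\ \kappa\in\mathfrak k,\ c_v\in\mathbb R\Big\}.$$
Restricting to the flat parts and using (4) bounds $\kappa$ by the $L^2$ norm of this function. The $J_v$ have disjoint supports, so
$$|\kappa|+\sum|c_v|\le CN\,\Big\|\langle\kappa,\nu\rangle+\sum c_vJ_v\Big\|_{L^2}.\tag{6}$$

To cover case (c), let $G$ be a finite group of isometries preserving $W$ and $\Sigma_\varphi$. A function is called invariant if its normal field is $G$-invariant. We assume:

> $(*)$ At each vertex with $k_v\ge3$, either $N_v$ is $\delta$-nonresonant, or $G$ contains the rotation by $2\pi/k_v$ about $C_v$.

In cases (a) and (b), $G$ is trivial. From now on $L$ denotes the Jacobi operator of $\Sigma_\varphi$.

**Proposition 6.** *There is $p$ such that, under (1) and $(*)$, every invariant $u\in H^2(\Sigma_\varphi)$ orthogonal to $K$ satisfies $\|u\|_{L^2}\le N^p\|Lu\|_{L^2}$.*

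Suppose this fails. Then there is a sequence of counterexamples with $p\to\infty$, $\|u\|_{L^2}=1$ and $\|Lu\|_{L^2}\le N^{-p}$. Along this sequence, call a quantity *negligible* if it is $O(N^{-m})$ for every $m$, and *tame* if it is $O(N^m)$ for some $m$. All bounds below are uniform over frequencies and sectors. Put
$$M=\big\lceil\sqrt{N_{\min}\log N}\,\big\rceil .$$
By (1), $M/N_{\min}\to0$, and $e^{-cM}$ is negligible. By elliptic estimates, $\|u\|_{H^2}$ is tame. We will need the following lemma.

**Lemma 7.** *Let $x_i,y_i$ $(i\in I)$ be finitely many fixed linear functionals on a finite-dimensional space $X$, with*
$$\sum_i\big(x_i(U)\overline{y_i(U')}-y_i(U)\overline{x_i(U')}\big)=0\qquad(U,U'\in X).$$
*Let $X^0=\bigcap\ker x_i$ and $I_0\subset I$. Suppose that a bounded sequence $U$ satisfies $x_i(U)=t_iy_i(U)+\text{negligible}$, with $t_i\to0$, and that:*

* *for one common sign, $\pm\operatorname{Re}t_i\ge|t_i|/2\ge c/N$ for all $i\in I_0$;*
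* *for each $i\notin I_0$, either $t_i=0$ or $y_i|_{X^0}=0$.*

*Then $U$ is at negligible distance from $X^{00}=X^0\cap\bigcap_{i\in I_0}\ker y_i$.*

*Proof.* We omit negligible errors. Write $U=U^0+U^1$, with $U^0\in X^0$ and $U^1$ in a fixed complement. Then
$$|U^1|\le C\sum_I|x_i(U)|\le C\sum_{I_0}|t_iy_i(U)|+o(1)|U^1|,$$
and the last term can be absorbed. The identity with $U'=U^0$ gives $\sum_{I_0}t_iy_i(U)\overline{y_i(U^0)}=0$. Hence
$$\tfrac12\sum_{I_0}|t_i||y_i(U)|^2\le C\Big(\sum_{I_0}|t_iy_i(U)|\Big)^2\le o(1)\sum_{I_0}|t_i||y_i(U)|^2 .$$
So $y_i(U)$ is negligible for $i\in I_0$, and then so is $U^1$. ∎

*Proof of Proposition 6.* We show that $u$ is at negligible distance from $K$, which is a contradiction.

**Step 1: localizing the error.** On each edge, identify the part of $\Sigma_\varphi$ where $s\ge R$ at both ends with its projection to the flat annulus. Extend $Lu$ by zero from this part. Solve $(\partial_r^2+\partial_z^2+4)w=Lu$ by convolving each Fourier coefficient with an even fundamental solution, choosing the decaying one for frequencies $|n|\ge3$. Then $\|w\|_{H^2}\le C\|Lu\|_{L^2}$.

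Subtract from $u$ these functions $w$, cut off by $\chi(s)$ at both ends. This change is negligible and preserves invariance. Now $Lu=0$ on the flat parts. By (3), $e^{s/4}Lu$ is negligible in $L^2$ near each $C_v$.

**Step 2: passing to the exact towers.** On a flat part adjacent to $v$, write
$$u=\sum_{|n|\le M}U_n(r)e^{inz}+H+H',\qquad U_n''=(n^2-4)U_n .$$
Here $H$ and $H'$ contain the frequencies $|n|>M$. The function $H$ decays away from $v$, and $H'$ decays away from the opposite vertex. Both have tame $H^2$ norm on the flat part. The $U_n$ extend to all $r$, and $H$ extends to $r\ge2r_0$. The function $H'$ extends to $0\le r\le3r_0$, where it is negligible in $H^2$.

Let $\varepsilon=1/N_v$. Define $\tilde u$ on the complete surface $S_\varepsilon/\tau^{N_v}$ by
$$\tilde u=u-\chi H'\quad(r\le3r_0),\qquad \tilde u=\sum_{|n|\le M}U_ne^{inz}+H\quad(r\ge2r_0).$$
Then $e^{s/4}L_\varepsilon\tilde u$ is negligible in $L^2$. Indeed, the contribution of $\chi H'$ is negligible by (3). The other new errors are supported in $s\ge r_0N_v$. They come from coefficients of size $O(e^{-s/2})$ acting on functions of size $e^{o(1)s}$ times a tame quantity.

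Decompose $\tilde u$ into the $2k_vN_v$ sectors with $\xi\in\frac1{N_v}\mathbb Z$. If $G$ contains the rotation in $(*)$, only sectors with $k_v\mid l$ occur. Components with $\operatorname{dist}(\xi,\mathbb Z)>\xi_0$ lie in $H^2$, so they are negligible by Proposition 5 and $(*)$.

Each remaining component has the form $e^{i\xi z}f$ in tower coordinates, with $\xi=n/N_v$ and $|\xi|\le\xi_0$. Its frequencies other than $n$ have modulus at least $N_v/2$ and decay. So $f\in X_l$, and Proposition 4 applies with $E$ negligible.

If $|n|>M$, the mode $n$ also decays, so $b=-\sqrt{\xi^2-4\varepsilon^2}\,a$. Proposition 4 gives either $|a|\le C(|\xi||a|+E)$ or $|\xi||a|\le C(\xi^2|a|+E)$. We fix $\xi_0$ small enough to absorb the first term on each right side. Then $a$ and $b$ are negligible, and by (iii) so is the whole component.

If $|n|\le M$, let $U_{n,j}$ be the coefficient on wing $j$ relative to the normal $\partial_t$. Define $a_l,b'_l$ by
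$$U_{n,j}(0)=\sum_la_le^{il\theta_j},\qquad U_{n,j}'(0)=\sum_lb_l'e^{il\theta_j}.$$
Up to a common unimodular factor coming from $\varphi_v$, the data in Proposition 4 are $(a,b)=(a_l,b_l'/N_v)$. Up to negligible errors, we therefore have at every vertex
$$|a_l|\le\frac C{N_v}|b_l'|\quad(l\ne\pm1),\qquad b_l'=\frac{n(n-2l)}{N_v}\,h_l\,a_l\quad(l=\pm1).\tag{7}$$

**Step 3: the frequencies $3\le|n|\le M$.** Integration by parts gives
$$\mathcal E_n:=\sum_{\text{edges}}\int_0^\ell|U_n'|^2+(n^2-4)|U_n|^2=-\sum_v2k_v\sum_lb'_l\,\overline{a_l}.\tag{8}$$
The trace inequality for $U_n$ and $U_n'$ gives
$$\sum_{v,l}\big(|n||a_l|^2+|b_l'|^2/|n|\big)\le C\mathcal E_n.$$
By (7), the right side of (8) is at most $C(M/N_{\min})\mathcal E_n$ plus a negligible multiple of $\mathcal E_n^{1/2}$. So $\mathcal E_n$ is negligible. Hence $U_n$ and its Cauchy data are negligible on every edge.

**Step 4: the frequencies $|n|\le2$.** We claim that $U_ne^{inz}$ is at negligible distance from the normal component on $W$ of a complex Killing field. By conjugation we may assume $n\ge0$.

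Apply Lemma 7 to the space $X$ of edgewise solutions of $U''=(n^2-4)U$, with $i=(v,l)$ and
$$(x_i,y_i)=\sqrt{2k_v}\,(a_l,b_l')\quad(l\neq\pm1),\qquad (x_i,y_i)=\sqrt{2k_v}\,(b'_l,-a_l)\quad(l=\pm1).$$
The required identity is Green's formula, and (7) provides numbers $t_i\to0$.

*Case $n=1$.* We show that $X^0=0$, and take $I_0=\emptyset$. At a vertex with $k_v=2$, the conditions $x_i=0$ say that the normal field continues in $C^1$ fashion along each of the two tori.

On the extra torus of $W_k'$ we thus get a smooth Jacobi field of frequency $1$. It vanishes, because at this frequency the eigenvalues of $-\Delta$ are $1+m^2\neq4$, with $m$ odd.

On $W_k$, decompose under $\operatorname{diag}(1,e^{i\pi/k})$, which permutes the $2k$ annuli cyclically. This diagonalizes the conditions at both $C_1$ and $C_2$. Each component solves $U''+3U=0$ on $[0,\pi/2]$, with a Dirichlet or Neumann condition at each end. It vanishes because $\sqrt3\notin\mathbb Z$.

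*Case $n=2$.* By (8), elements of $X^0$ are constant on each edge. So $y_i|_{X^0}=0$ for $l\ne\pm1$. For $l=1$ we have $t_i=0$. For $l=-1$ we have $N_vt_i=-8h_{-1}\to8d>0$, where $d$ is the constant of the tower of order $k_v$. Take $I_0=\{l=-1\}$.

For an element of $X^{00}$, only $a_1$ can be nonzero at each vertex. If the element vanishes on one edge, it vanishes on all adjacent edges, and hence everywhere. So $\dim X^{00}\le1$. By (4), $X^{00}$ is spanned by the Killing field of frequency $2$.

*Case $n=0$.* By Proposition 4, $t_i=0$ for $l=0,\pm1$, while $N_vt_i\to\alpha_l<0$ otherwise. Take $I_0=\{l\ne0,\pm1\}$.

For an element of $X^{00}$, only $b_0'$ and $a_{\pm1}$ can be nonzero. By (4), on the edges at $v$ it agrees with the normal component of a complexified infinitesimal rotation $\kappa_v\in\mathbb C^3$ of the base $\mathbb S^2$. If an edge joins $v$ to $v'$, then $\kappa_v-\kappa_{v'}$ is tangent to that edge. So it is a multiple of the pole of the great circle containing the edge.

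For $W_k$, the two vertices are joined by edges with independent poles, so $\kappa_v=\kappa_{v'}$. For $W_k'$, each edge lies on a triangle whose three poles are independent. The three differences around the triangle sum to zero, so each vanishes. In both cases all $\kappa_v$ agree, which proves the claim.

**Step 5: conclusion.** Let $\kappa$ be the sum of the Killing fields found in Step 4. It is bounded. Subtract from each $\tilde u$ the exact Jacobi field induced by $\kappa$. All Cauchy data with $|n|\le M$, and the corresponding solutions on the edges, are now negligible. By Proposition 4(iii), what remains on $r\le3r_0$ is a multiple of $J_\varepsilon$ plus a negligible function.

On $3r_0\le r\le\ell-3r_0$, both $H$ and $H'$ are negligible. Near $C_v$, the surface $\Sigma_\varphi$ differs negligibly from the exact tower. Hence $u$ is at negligible distance from $K$. ∎

## 5. Proof of Theorem A

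In cases (a) and (b), let $G$ be trivial and let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^V$.

In case (c), let $G$ be the group of diagonal matrices whose entries are $k$th roots of unity. Since $k\mid N_v$, the stabilizer of $C_v$ acts on its tower by powers of $\rho$ and $\tau$. The circles $C'_j$ form two orbits, according to the parity of $j$. Choose the phase freely at one vertex of each orbit, and transport the tower by $G$. This gives a torus $\mathbb T$ of $G$-invariant surfaces $\Sigma_\varphi$.

In all cases $(*)$ holds, and the normal velocities along $\mathbb T$ are exactly the invariant combinations of the $J_v$.

Fix the exponent given by Proposition 6. Call a quantity *exponentially small* if it is at most $N^Ce^{-cN_{\min}}$. By enlarging $p$ in (1), we can make each such quantity below at most $e^{-cN_{\min}/2}$, and smaller than any prescribed power of $1/N$.

**Solving modulo $K$.** Let $\Pi$ be the $L^2$ projection onto $K^\perp$. Applied to the normal component of a Killing field, $L$ gives a tangential derivative of the mean curvature. So $L|_K$ is exponentially small by (6). By self-adjointness, so is $(1-\Pi)L$.

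Proposition 6 now shows that $\Pi L$ is invertible on the invariant functions in $K^\perp$. By Schauder estimates at scale $1/N$, its inverse $C^{0,\alpha}\to C^{2,\alpha}$ has norm at most $N^C$.

The mean curvature of the normal graph of $u$ is
$$\mathsf H(\varphi,u)=\mathsf H(\varphi,0)+Lu+\mathsf Q(u).$$
On a ball of radius $N^{-C}$ in $C^{2,\alpha}$,
$$\|\mathsf Q(u)-\mathsf Q(u')\|_{C^{0,\alpha}}\le N^C(\|u\|_{C^{2,\alpha}}+\|u'\|_{C^{2,\alpha}})\|u-u'\|_{C^{2,\alpha}} .$$
Since $\mathsf H(\varphi,0)$ is exponentially small, the contraction principle gives an exponentially small invariant function $u_\varphi\perp K$ with
$$\mathsf H_\varphi:=\mathsf H(\varphi,u_\varphi)\in K .$$
Its graph $\mathcal M_\varphi$ is embedded.

Identify nearby surfaces $\Sigma_\varphi$ by flowing along the Hopf field near each $C_v$, cut off within the flat parts. Under this identification, $\mathsf H(\varphi,0)$ is independent of $\varphi$. The $\varphi$-derivatives of $\Pi$ and of the coefficients of $\mathsf H$ are bounded by $N^C$. Apply the implicit function theorem to $\Pi\mathsf H(\varphi,u)+(1-\Pi)u=0$. It shows that $u_\varphi$ is $C^1$ in $\varphi$, with exponentially small derivative.

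**Removing the obstruction.** Choose $\varphi$ minimizing $\operatorname{Area}(\mathcal M_\varphi)$ on the compact torus $\mathbb T$. By the first variation formula, $\mathsf H_\varphi$ is orthogonal on $\mathcal M_\varphi$ to the normal velocities of this family. It is also orthogonal to the normal components of all Killing fields, because isometries preserve area.

These test functions differ by exponentially small amounts from the corresponding elements of $K$, and the same holds for the area forms. The function $\mathsf H_\varphi$ is itself an invariant element of $K$, so we may test against the corresponding variation. By (6), $\|\mathsf H_\varphi\|_{L^2}^2$ is then at most an exponentially small multiple of itself. Hence $\mathsf H_\varphi=0$.

Thus $\mathcal M_\varphi$ is minimal, and smooth by elliptic regularity. The remaining assertions hold for $\Sigma_\varphi$, and therefore for $\mathcal M_\varphi$. ∎

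## 6. Proof of Theorem B

**Nonresonant integers.** Let $k\ge3$, and suppose that three consecutive integers all fail to be $\delta$-nonresonant. Two of them fail with the same sign, so $\xi_k$ or $2\xi_k$ is within $2\delta$ of $\mathbb Z$. For small $\delta$ this forces $\xi_k=1/2$. But then the two signs give the same condition, and it cannot fail for two consecutive integers. This is a contradiction. Fix such a small $\delta$.

**Choice of data.** Let $W=W_k'$ and let $g$ be large. Write $N_1,N_2,N_1',\dots,N'_{2k}$ for the numbers of periods. Choose $N_1,N_2,N_1',\dots,N_{2k-1}'$ pairwise distinct in $[g/(20k),\,g/(10k)]$, with $N_2'=N_1'+1$. If $k\geq 3$, take $N_1$ and $N_2$ to be $\delta$-nonresonant. There are at least $cg^{2k}$ such choices. Define $N'_{2k}$ by
$$g=1+(k-1)(N_1+N_2)+\sum_jN_j' .$$
Then $g/2\le N'_{2k}\le g$. So (1) holds, and Theorem A gives a minimal surface of genus $g$ for each choice.

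**Congruences.** Suppose that $A\in O(4)$ maps one of these surfaces, $\mathcal M$, to another, $\mathcal M^*$, possibly the same one. Let $\Sigma$ and $\Sigma^*$ be their initial surfaces. Both surfaces tend to $W$ in Hausdorff distance as $g\to\infty$. The group $\operatorname{Sym}(W)$ contains the Hopf circle. By compactness, we can therefore write
$$A=\exp(\kappa)A_0,\qquad A_0\in\operatorname{Sym}(W),\quad\kappa\in\mathfrak k,\quad|\kappa|=o(1).$$

Over the flat parts, both surfaces are within $e^{-cg}$ of $W$. So the normal component of $\kappa$ is $O(e^{-cg}+|\kappa|^2)$ on $3r_0\le r\le\ell-3r_0$. By (4), $|\kappa|=O(e^{-cg})$. Thus $A_0\Sigma$ is within $O(e^{-cg})$ of $\Sigma^*$.

By (T1) and Lemma 3, an initial surface meets $C_v$ uniformly transversally, in exactly $2N_v$ equally spaced points. The map $A_0$ permutes the circles and matches these finite sets up to $O(e^{-cg})$. So it matches the numbers of periods. Each congruence class therefore arises from at most $(2k+2)!$ of our choices.

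**Symmetries.** Now let $\mathcal M^*=\mathcal M$. The numbers of periods are distinct, so $A_0$ preserves every $C_v$. By (4), the Hopf field spans the Killing fields tangent to $W$. So $A_0$ is unitary or antiunitary. The isometry it induces on $\mathbb S^2$ fixes all vertices, and the vertices span $\mathbb R^3$. Hence $A_0=e^{it}$ is a scalar.

The intersection points on $C_1'$ and $C_2'$ show that $t$ is within $O(e^{-cg})$ of both $\frac\pi{N_1'}\mathbb Z$ and $\frac\pi{N_1'+1}\mathbb Z$. Distinct points of these two sets are at least $g^{-2}$ apart. So $t$ is within $O(e^{-cg})$ of their intersection, which is $\pi\mathbb Z$.

One of $N_1',N_2'$ is odd. On the corresponding tower, $-\mathrm{Id}$ acts as translation by an odd multiple of $\pi$. By (T1) this is not a symmetry of $S$, so it moves $\Sigma$ by at least $c/g$. Therefore $t$ is close to $2\pi\mathbb Z$.

Every symmetry of $\mathcal M$ is thus within $O(e^{-cg})$ of the identity. A small neighborhood of the identity in $O(4)$ contains no nontrivial subgroup, so the symmetry group of $\mathcal M$ is trivial. The statement about areas follows from varifold convergence to $W_k'$. ∎
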